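\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bQ}{\mathbf{Q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Reduction mod $p$ and Breuil's lattice conjecture]{Reduction mod $p$ of Deligne--Lusztig Representations of $GL_n(\F_q)$ and Breuil's Lattice Conjecture}
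\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Taylor--Wiles patching functor for $GL_n$, by a purely local formula, on all integral models of a generic tame type. The dimension $n$ is arbitrary and the residual representation may be wildly ramified. We require that its Breuil--Kisin module have elementary divisors $v^{n-1},\dots,v,1$.

As an application, we prove Breuil's lattice conjecture in these cases for definite unitary groups of any rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a power of a prime $p$. A Deligne--Lusztig representation of $GL_n(\F_q)$ over a $p$-adic field usually has many integral models, and one wants to know which of them occur in cohomology. For cuspidal representations of $GL_2(\F_q)$ of small weight $k$, Reduzzi \cite{Red}, building on Haastert and Jantzen \cite{HJ}, treated the crystalline cohomology of the Drinfeld curve. The model found there reduces to the quotient of $\mathrm{Sym}^{k+q-1}$ by a copy of $\mathrm{Sym}^k$.

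For the cohomology of arithmetic manifolds, the question is the subject of a conjecture of Breuil \cite{Br}. Let $r$ be an automorphic Galois representation whose restriction $\rho$ to the places above $p$ is potentially crystalline, with Hodge--Tate weights $(n-1,\dots,1,0)$ and tame inertial type $\tau$. The eigenspace of $r$ in completed cohomology contains a Deligne--Lusztig representation $\sigma(\tau)$, and integral cohomology cuts out a lattice in it. The conjecture says that this lattice depends only on $\rho$. This is a necessary condition for completed cohomology to realize a $p$-adic local Langlands correspondence.

In generic situations the conjecture was proved for $n=2$ by Emerton, Gee and Savitt \cite{EGS}; see \cite{Chan} for higher weights. For $n=3$ and semisimple $\rb$ it was proved by Le, Le Hung, Levin and Morra \cite{Lat}, after a first case in \cite{Le1}. These proofs compute the deformation rings case by case. They also use that the reduction of $\sigma(\tau)$ is multiplicity free, so that a lattice is described by a list of valuations. This fails for $n\geq4$.

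In this paper $n$ is arbitrary. We call the pair $(\rb,\tau)$ \emph{nondegenerate} if the Frobenius matrices of the mod $p$ Breuil--Kisin module of $\rb$ of type $\tau$ have elementary divisors exactly $v^{n-1},\dots,v,1$ (Definition \ref{nondeg}). In other words, the Hodge type does not drop on reduction. Our main result is the following (cf. Theorem \ref{global}):

\bigskip

\noindent\textbf{Theorem A.} \textit{Let $r$ come from a definite unitary group of rank $n$, in the setting of Section \ref{auto}. In particular $p$ is unramified, and $\overline r$ satisfies the Taylor--Wiles hypotheses and is potentially diagonalizably automorphic. If $\tau$ is generic and $(\rb,\tau)$ is nondegenerate, then the lattice in $\sigma(\tau)$ cut out by completed cohomology depends, up to homothety, only on $\rho$.}

\bigskip

The genericity condition is explicit. Nondegeneracy is automatic for $n=2$, and for $n=3$ it excludes one shape at each embedding. For any $n$ it holds when $\rb$ is Fontaine--Laffaille of weight $\lambda$ and $\sigma(\tau)$ is any Deligne--Lusztig representation with parameter $\lambda$, for instance a principal series or a cuspidal one (Remark \ref{scope}). For $n\geq4$ there are many degenerate pairs, and for these the conjecture remains open.

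We deduce Theorem A from a formula for the patching functor. Let $\Lambda$ be the group algebra of the finite group over the coefficient ring. The type $\sigma(\tau)$ occurs in an indecomposable projective $\Lambda$-module $P$ whose rational constituents are indexed by the Weyl group. Let $Z=\End_\Lambda(P)$, and let $R$ be the deformation ring for all of these types together. In Section \ref{rep} we define an idempotent $e\in\Lambda$. Then (cf. Theorems \ref{free} and \ref{formula}):

\bigskip

\noindent\textbf{Theorem B.} \textit{Under the same hypotheses $R$ is a complete intersection, and the patched module of $P$ is free over a power series ring over $R$. Up to patching variables and a constant multiplicity, the patched module of any subquotient $V$ of $P$ is}
\[
\Hom_Z(eP,R)\otimes_{e\Lambda e}eV .
\]

\medskip

In Section \ref{rep} we compare $eP$ with Soergel's modular category $\mathsf O$ \cite{So}. Its standard objects are Weyl modules which generalize $\mathrm{Sym}^{k+p-1}$, and applying $e$ generalizes the removal of $\mathrm{Sym}^k$ in \cite{Red}. The comparison yields a congruence number $p^{\ell}$ for $P$ and a double centralizer property. In Section \ref{gal} we find the same number $p^\ell$ as a Jacobian determinant for $R$. In Section \ref{int} the numerical criterion of Wiles, Lenstra and Diamond turns this coincidence into freeness, and the double centralizer property gives the formula. The last section contains the global consequences, which include an automorphy lifting theorem.

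Several ingredients come from earlier work. The study of lattices through Weyl modules appears in \cite{BP,Lat}. Our Frobenius matrices and the approximate monodromy condition are those of \cite{MLM}. Deformation rings for several types at once are used in \cite{Le2,BHHMS,K1}, and the numerical criterion is applied to patched modules in \cite{IKM}. In characteristic zero, the Steinberg variety and category $\mathsf O$ were related to patching in \cite{BHS,HHS}. A related picture mod $p$, at the level of cycles, is developed in \cite{FLH}.

\section{Reduction of Deligne--Lusztig representations}\label{rep}

Let $n\geq2$. Let $K$ be a finite product of unramified extensions of $\mathbb Q_p$, of total degree $f$, let $k_K$ be the product of the residue fields, and put $\Gamma=GL_n(k_K)$. Let $\OO$ be the ring of integers of a large finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $\F$, and put $\Lambda=\OO[\Gamma]$.

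Let $J$ be the set of homomorphisms $k_K\to\F$, and write $j-1$ for $x\mapsto j(x)^p$. We view $\Gamma$ inside the algebraic group $G=GL_n^J$. Let $B=TU$ and $B^-=TU^-$ be the upper and lower Borel subgroups, $\XX=(\mathbb Z^n)^J$ the character group, and $W=S_n^J$ the Weyl group, with length $\ell$ and longest element $w_0$. Put
\[
\eta=(n-1,\dots,0)_{j\in J},\qquad N=\ell(w_0)=fn(n-1)/2,\qquad (\pi\lambda)_j=\lambda_{j-1}.
\]
The shift $\pi$ also acts on $W$. For a $G$-module $V$, let $V^{[1]}$ be its pullback by the Frobenius endomorphism with fixed group $\Gamma$. A weight $\lambda$ of $V$ gives the weight $p\pi\lambda$ of $V^{[1]}$, and $V^{[1]}=V$ as $\Gamma$-modules.

Put $m=fn^2+100n$. A weight $b$ is \emph{generic} if $m\leq\langle b,\alpha^\vee\rangle\leq p-m$ for all positive roots $\alpha$. A weight is \emph{small} if its coordinates have absolute value at most $10n$. Modules with small weights are semisimple. We fix a generic $b$, and an element $u\in W$ which will be specified in Section \ref{gal}. For small $c,c'$ we have
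\begin{equation}\label{gen}
w(b+c)\equiv w'(b+c')\pmod{p\XX}\quad\Longrightarrow\quad w=w',\ c=c'.
\end{equation}

\subsection{Definition of the $G$-modules $V_w$}

We use the notation of \cite{Ja}. For $w\in W$ let $\omega_w$ be the dominant weight, with last coordinate $0$ in each factor, such that
\[
\lambda_w=(p-1)\eta+wb-p\pi\omega_w
\]
is $p$-restricted. Its coordinates lie in $[0,n-1]$, and $\omega_{w_0}=0$. Let $V_w$ be the Weyl module of highest weight $(p-1)\eta+wb$. Its head is $L_w=L(\lambda_w)\otimes L(\omega_w)^{[1]}$.

For small $c$ put $\lambda_w(c)=\lambda_w+wc$ and $\sigma(w,c)=L(\lambda_w(c))|_\Gamma$. These simple $\Gamma$-modules are pairwise distinct. Indeed, an isomorphism forces the highest weights to differ by $(p\pi-1)\zeta$ with $\zeta$ central and of size at most $n+2$, and genericity then gives $w=w'$, $\zeta=0$ and $c=c'$.

Let $Q(\lambda)$ be the tilting module which lifts the projective cover of $L(\lambda)$ over the Frobenius kernel $G_1$ \cite[II.11.11, E.9]{Ja}. By genericity and the formula of Chastkofsky and Jantzen, $Q(\lambda_w(c))|_\Gamma$ is the projective cover, and so the injective hull, of $\sigma(w,c)$ (\cite{Ja81}, \cite[Ch.~10]{Hum}).

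Let $\mathcal C_c$ be the category of finite dimensional $G$-modules whose composition factors $L(\mu)$ satisfy $\mu+\eta\in W(b+c)+p\XX$. Let $\pr_c$ be the projection onto it. By \eqref{gen} and the translation principle,
\begin{equation}\label{transl}
\pr_{c+\varepsilon}\bigl(L(\lambda_w(c))\otimes H\bigr)\simeq L(\lambda_w(c+\varepsilon))^{\oplus\dim H_\varepsilon},
\end{equation}
provided that $c$ and its sums with the weights of $H$ are small. These summands exhaust the tensor product, and the same holds with $Q$ in place of $L$. In particular
\begin{equation}\label{restr}
\bigl(L(\lambda_w)\otimes H^{[1]}\bigr)|_\Gamma\simeq\bigoplus\nolimits_\varepsilon\sigma(w,\varepsilon)^{\oplus\dim H_\varepsilon}.
\end{equation}

Let $\mathcal A$ be the Serre category generated by the $L(\mu)$ with $\mu\uparrow(p-1)\eta+b$. A reflection which lowers an alcove weakly lowers each of its vertices. Hence such a $\mu$ has the form $(p-1)\eta+wb-p\beta$, with $\beta$ a sum of positive roots. So the simple objects of $\mathcal A$ have the form $L(\lambda_w)\otimes L(\nu)^{[1]}$ with $\nu\leq\omega_w$.

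\begin{definition}
Put $\sigma_w=\sigma(w,u\omega_w)$. Choose orthogonal idempotents $e_w\in\Lambda$, defined over the Witt vectors of $\F$, such that $\Lambda e_w$ is the projective cover of $\sigma_w$. Put
\[
e=\sum\nolimits_we_w,\qquad P=\Lambda e_{w_0},\qquad Z=\End_\Lambda(P).
\]
\end{definition}

By \eqref{restr}, $\dim e_wV=[V:L_w]$ for all $V\in\mathcal A$.

Put $\bQ_w=Q(\lambda_w)\otimes L(\omega_w)^{[1]}$. For $V\in\mathcal A$, the module $\Hom_{G_1}(Q(\lambda_w),V)$ is the twist of a module with small weights, so it is semisimple. Therefore $\Hom_G(\bQ_w,V)$ is exact in $V$, of dimension $[V:L_w]$. The same is true of $\Hom_G(V,\bQ_w)$.

The module $\bT=\bQ_{w_0}$ lies in $\mathcal A$ and restricts to $P/\varpi$. It has a Weyl filtration in which each $V_z$, $z\in W$, occurs once. Write $d_{z,w}=[V_z:L_w]$. Then $d_{z,z}=d_{z,w_0}=1$, and by strong linkage
\begin{equation}\label{triang}
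d_{z,w}\neq0\quad\Longrightarrow\quad z=w\ \text{ or }\ \ell(z)<\ell(w).
\end{equation}

Soergel's category $\mathsf O$ is the quotient of $\mathcal A$ by the simple objects other than the $L_w$. We need the following results of \cite[\S2]{So} and \cite[19.8]{AJS}. They pass to our $G$ and $b$ by translation and restriction to the derived group.

\begin{theorem}\label{soergel}
\begin{enumerate}
\item $\End_G(\bT)$ is isomorphic to the coinvariant algebra of $W$ over $\F$.
\item The projective cover of $L_w$ in $\mathsf O$ has a filtration in which $V_z$ occurs $d_{z,w}$ times.
\item The functor $\Hom(\bT,-)$ is faithful on projective objects of $\mathsf O$. Equivalently, these objects embed in direct sums of copies of $\bT$.
\end{enumerate}
\end{theorem}

\subsection{An identity in $K_0(\Gamma)$}

For $s\in W$ and $\mu\in\XX$ let $\Theta_s(\mu)$ be the Deligne--Lusztig character, with the sign which makes its degree positive. It is denoted $R_s(\mu)$ in \cite{MLM}, and it depends only on $\mu$ modulo $(p\pi-s)\XX$. By genericity, the $\Theta_s(b+c)$ with $s\in W$ and $c$ small are irreducible and pairwise distinct. We have (\cite[7.12]{DL}, \cite{Ja81})
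\begin{equation}\label{DLformula}
\mathrm{St}\cdot\sum\nolimits_{x\in W}\mathrm e^{x\mu}=\sum\nolimits_{s\in W}\Theta_s(\mu),\qquad \mathrm{St}=L((p-1)\eta).
\end{equation}
It is convenient to write
\[
\Theta^z=\Theta_s(b),\qquad\text{where } z=\pi(u^{-1}s).
\]

\begin{proposition}\label{K0}
\begin{enumerate}
\item Let $d\in\XX$ have coordinates in $[-n,n]$. The projective $\Lambda$-cover of $\sigma(w_0,d)$ is a lattice in $\bigoplus_s\Theta_s(b+d)$. Its simple subquotients are the $\sigma(w,d+\varepsilon)$ with $w\in W$ and $\varepsilon$ a weight of $L(\omega_w)$.
\item The multiplicity of $\sigma_w$ in the reduction of $\Theta^z$ is $d_{z,w}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\ch\bT=\ch\mathrm{St}\cdot\sum_x\mathrm e^{xb}$. So for $d=0$, part (1) follows from \eqref{DLformula}, \eqref{restr} and the list of simple objects of $\mathcal A$. The same argument applies to $b+d$.

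For (2), let $Y(\mu)$ be the baby Verma module for $G_1T$ with character $\ch\mathrm{St}\cdot\mathrm e^\mu$. By \cite[II.11.4]{Ja},
\[
\ch Q(\lambda_w(c))=\ch\mathrm{St}\cdot\sum\nolimits_\mu[Y(\mu):\widehat L(\lambda_w(c))]\,\mathrm e^\mu .
\]
The sum is $W$-invariant. Each orbit in it is regular and has a unique member $b+c+p\pi\nu$, where the coordinates of $\nu$ have size at most $n+1$. By \eqref{DLformula} this orbit contributes $\sum_s\Theta_s(b+c+s\nu)$. By Brauer reciprocity and translation, the multiplicity of $\sigma(w,c)$ in $\Theta_s(b)$ is therefore
\[
[Y(b):\widehat L(\lambda_w+p\pi s^{-1}c)].
\]
Take $c=u\omega_w$ and apply $z=\pi(u^{-1}s)$ to the characters. The multiplicity becomes $a_{w,\omega_w}$, where
\[
\ch Y(zb)=\sum\nolimits_{w,\nu}a_{w,\nu}\ch L(\lambda_w)\,\mathrm e^{p\pi\nu}.
\]
Since $\sum_z\ch Y(zb)=\ch\bT$, each $\nu$ which occurs here is a weight of $L(\omega_w)$. For such $\nu$, the Weyl character $\chi(\nu)$ is $\pm\chi(\omega_w)$ only if $\nu=\omega_w$. Finally $\ch V_z=\sum a_{w,\nu}\ch L(\lambda_w)\chi(\nu)^{[1]}$ by \cite[II.9.14]{Ja}. Hence $a_{w,\omega_w}=d_{z,w}$.
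\end{proof}

\begin{remark}
Let $\Gamma=GL_2(\F_p)$, $b=(k,0)$ and $u=w_0$. Then $V_1$ has the character of $\mathrm{Sym}^{k+p-1}$, and the only constituent killed by $e$ is $\mathrm{Sym}^k$. The representation $\Theta^1$ is the cuspidal representation studied in \cite{Red}.
\end{remark}

\subsection{Restricting to the finite group}

We now show that applying $e$ does not split the extensions present in $\mathsf O$. For $w,w'\in W$ write $L=L(\omega_w)$, $L'=L(\omega_{w'})$, $c=u\omega_w$ and $c'=u\omega_{w'}$.

\begin{lemma}\label{fusion}
Let $H$ be a $G$-module whose weights have coordinates in $[-n,n]$, and let $\beta:L\otimes H\to L'$ be a nonzero $G$-map. For $A\in\mathcal C_0$ consider
\[
\theta_A:\ \pr_c(A\otimes L)\otimes H\xrightarrow{1\otimes\beta}A\otimes L'\longrightarrow\pr_{c'}(A\otimes L').
\]
Then $\theta_A\neq0$ for $A=L(\lambda_w)$.
\end{lemma}

\begin{proof}
Let $\Psi(V)$ be the dual of the space of maps from $V$ to the injective hull of $L(\lambda_w(c'))$. This functor is exact, and its dimension is the multiplicity of $L(\lambda_w(c'))$. Put $x=w_0(wu)^{-1}$, $i=\ell(x)$ and $\mu=x\cdot\lambda_w$, for the dot action. Then
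\[
\mu+w_0\omega_w=x\cdot\lambda_w(c),\qquad \mu+w_0\omega_{w'}=x\cdot\lambda_w(c').
\]
Write $H^j=R^j\mathrm{ind}_{B^-}^G$, and let $\varepsilon$ be small. By \eqref{gen} and \cite[II.6.15, 6.16]{Ja}, the space $\Psi H^j(\mu+\varepsilon)$ is a line if $j=i$ and $\varepsilon=w_0\omega_{w'}$, and is zero otherwise. So on $B^-$-modules with small weights, the functor $Y\mapsto\Psi H^i(\mu\otimes Y)$ is exact, of dimension $\dim Y_{w_0\omega_{w'}}$.

Let $L_-\subset L$ be the lowest weight line. The subspace $L_-\otimes H$ generates $L\otimes H$ under $G$. Hence $\beta(L_-\otimes H)$ is a nonzero $B^-$-submodule of $L'$, and it contains the lowest weight line. Our functor therefore sends $L_-\otimes H\to L'$ to a nonzero map. Put $A=H^i(\mu)$. By the tensor identity, this map is obtained by applying $\Psi$ to
\[
H^i(x\cdot\lambda_w(c))\otimes H\longrightarrow A\otimes L\otimes H\longrightarrow A\otimes L'.
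\]
The first arrow lands in $\pr_c(A\otimes L)\otimes H$. Thus $\Psi(\theta_A)\neq0$.

The source and target of $\Psi(\theta_A)$ are exact functors of $A$. By \eqref{transl}, both kill every simple object of $\mathcal C_0$ other than $L(\lambda_w)$. This object occurs once in $H^i(\mu)$, so $\Psi(\theta_{L(\lambda_w)})\neq0$.
\end{proof}

\begin{proposition}\label{generation}
If $V\in\mathcal A$ is a quotient of $\bQ_w$, there is $y\in e_wV$ with $e\Lambda y=eV$.
\end{proposition}

\begin{proof}
Put $\overline P_w=\pr_c(Q(\lambda_w)\otimes L)$. It is a $\Gamma$-summand of $\bQ_w$, isomorphic to $\Lambda e_w/\varpi$. We first show that every nonzero $G$-map $\bQ_w\to\bQ_{w'}$ has a nonzero component $\overline P_w\to\overline P_{w'}$.

More generally, let $V'\in\mathcal C_0$ and let $\gamma:Q(\lambda_w)\otimes(L\otimes L'^*)^{[1]}\to V'$ be a nonzero $G$-map. By adjunction it gives a $\Gamma$-map
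\[
\overline P_w\subset Q(\lambda_w)\otimes L^{[1]}\longrightarrow V'\otimes L'^{[1]}=V'\otimes L'\longrightarrow\pr_{c'}(V'\otimes L').
\]
We claim that this is nonzero; the case $V'=Q(\lambda_{w'})$ is the one we need. The construction is natural in $V'$ and its target is exact in $V'$. So we may replace $V'$ by the image of $\gamma$, and then by a simple quotient. Now $V'=L(\lambda_w)\otimes(H^*)^{[1]}$, and $\gamma$ is the tensor product of $Q(\lambda_w)\to L(\lambda_w)$ with the twist of a surjection $L\otimes L'^*\to H^*$. Our map is then the surjection $\overline P_w\to\pr_c(L(\lambda_w)\otimes L)$ followed by the adjoint of $\theta_{L(\lambda_w)}$. Lemma \ref{fusion} proves the claim.

Next, projection defines a natural map
\[
\Hom_G(V,\bQ_{w'})\longrightarrow\Hom_\Gamma(V,\overline P_{w'})
\]
between exact functors on $\mathcal A$. For $V=L_{w'}$ it is a nonzero map of lines, and for the other simple objects both sides vanish. So it is always bijective.

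Finally let $\bQ_w\to V$ be onto, and let $V''$ be the image of $\overline P_w$. If $e_{w'}(V/V'')\neq0$, some nonzero $\Gamma$-map $V\to\overline P_{w'}$ kills $V''$. It comes from a nonzero $G$-map $V\to\bQ_{w'}$. The composite $\bQ_w\to\bQ_{w'}$ is then nonzero with zero component, a contradiction. So $eV''=eV$, and $V''$ is generated by a vector of $e_wV$.
\end{proof}

\subsection{Two properties of the lattice $P$}

We have $P[1/p]=\bigoplus_z\Theta^z$, so $Z\subset\OO^W$. For $\Sigma\subset W$ put $P[\Sigma]=P\cap\bigoplus_{z\in\Sigma}\Theta^z$. Let $P^z$ be the projection of $P$ to $\Theta^z$. The next two statements are preserved by extension of scalars, so in their proofs we take $\OO$ unramified.

\begin{proposition}\label{centralizer}
The map $e\Lambda e\to\End_Z(eP)$ is surjective.
\end{proposition}

\begin{proof}
It is surjective after inverting $p$. So it suffices to show that each map $e\Lambda e_w\to\Hom_\OO(e_wP,eP)$ has the same rank mod $p$ as in characteristic zero. By Proposition \ref{K0}, the latter rank is $\sum_{z,w'}d_{z,w}d_{z,w'}$.

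By Theorem \ref{soergel}(3), the projective cover of $L_w$ in $\mathcal A$ has a map to some $\bT^{\oplus a}$ which is injective in $\mathsf O$. Its image $V$ has head $L_w$, so it is a quotient of $\bQ_w$. By Theorem \ref{soergel}(2), $\dim eV=\sum_{z,w'}d_{z,w}d_{z,w'}$. Take $y$ as in Proposition \ref{generation}. An element of $e\Lambda e_w$ which kills $e_w\bT$ also kills $y$. Hence the rank mod $p$ is at least $\dim e\Lambda y=\dim eV$.
\end{proof}

\begin{proposition}\label{congruence}
For every $z\in W$ we have $e_zP[z]=p^{\ell(z)}e_zP^z$.
\end{proposition}

\begin{proof}
List $W$ as $z_1,z_2,\dots$ by nondecreasing length, and put $\Sigma_i=\{z_1,\dots,z_i\}$. An extension of $V_z$ by $V_{z'}$ splits unless $\ell(z')<\ell(z)$. So $\bT$ has an increasing filtration $\bT_i$ with quotients $V_{z_i}$, and the layer belonging to a given length is a direct sum.

Let $P_i\subset P$ be generated by the $e_wP$ with $w\in\Sigma_i$. By \eqref{triang}, $P_i\subset P[\Sigma_i]$. The module $\bT_i$ is a sum of quotients of the $\bQ_w$ with $w\in\Sigma_i$. So by Proposition \ref{generation} the image of $eP_i$ in $\bT$ contains $e\bT_i$. By Proposition \ref{K0}, $\dim e\bT_i$ is the rank of $eP[\Sigma_i]$. Hence
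\begin{equation}\label{filt}
eP_i=eP[\Sigma_i],\quad\text{and its reduction is }e\bT_i .
\end{equation}

Let $\mathfrak m$ be the maximal ideal of $Z$, so that $\mathfrak m\subset p\OO^W$. By counting dimensions, $Z/p=\End_G(\bT)$, which is the coinvariant algebra. Let $I_l\subset Z$ be the ideal of elements supported in lengths at most $l$. By \eqref{filt}, the reductions of these ideals satisfy
\[
\overline I_l/\overline I_{l-1}=\bigoplus\nolimits_{\ell(z)=l}\Hom_\Gamma(\bT,V_z).
\]
Each summand is a line and is killed by $\mathfrak m$. So $\overline{\mathfrak m}^{\,N-l}\subset\overline I_l$. Both sides have dimension $\#\{z:\ell(z)\leq l\}$, so they are equal. It follows that
\[
I_l\subset\mathfrak mI_{l+1}+(pZ\cap I_{l+1})=\mathfrak mI_{l+1},
\]
and therefore $I_l\subset p^{N-l}\OO^W$.

Let $p^{c_i}\OO$ be the set of $z_i$-coordinates of the elements of $Z$ supported on $\Sigma_i$. We have shown that $c_i\geq N-\ell(z_i)$, and $\sum c_i$ is the length of $\OO^W/Z$. Now $\Lambda$ is self-dual for the form $|\Gamma|^{-1}\sum_\chi\chi(1)\chi(xy)$, and for $\chi=\Theta^z$ the coefficient $\chi(1)/|\Gamma|$ has valuation $-N$. So $Z=e_{w_0}\Lambda e_{w_0}$ is self-dual, while the dual of $\OO^W$ is $p^N\OO^W$. The length of $\OO^W/Z$ is thus $N|W|/2=\sum_z(N-\ell(z))$. We conclude that $c_i=N-\ell(z_i)$ for all $i$.

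Let $z=z_i$. Let $x$ and $y$ generate the images of $e_z\Lambda e_{w_0}$ and $e_{w_0}\Lambda e_z$ in $\End(\Theta^z)$; both images have rank one. By \eqref{filt}, the elements of $Z$ supported on $\Sigma_i$ form $\sum_{w\in\Sigma_i}e_{w_0}\Lambda e_w\Lambda e_{w_0}$. Only $w=z$ contributes to the $z$-coordinate, so the trace of $yx$ has valuation $N-\ell(z)$. Finally $e_zP^z=\OO x$, and by self-duality $e_zP[z]$ is the dual of $\OO y$. This dual is $p^{\ell(z)}\OO x$.
\end{proof}

\section{Reduction of potentially crystalline representations}\label{gal}

Let $\rb$ be an $n$-dimensional representation of $G_K$ over $\F$, meaning one representation for each factor of $K$. Let $R^\square$ be the completed tensor product of the framed deformation rings, and let $d_0$ be $n^2$ times the number of factors.

We follow the normalizations of \cite{MLM}. In particular $\tau(s,\mu)$ is the tame inertial type with $\sigma(\tau(s,\mu))=\Theta_s(\mu)$. Let $R^\tau$ be the reduced $\OO$-flat quotient of $R^\square$ for potentially crystalline lifts of type $\tau$ and Hodge--Tate weights $\eta$. If it is nonzero, it is equidimensional of relative dimension $d_0+N$ \cite{Ki2}.

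\subsection{Frobenius matrices}

Let $K_\infty$ be obtained by adjoining compatible $p$-power roots of $-p$. Representations of $G_{K_\infty}$ correspond to \'etale $\varphi$-modules in a variable $v$. A basis of such a module gives a $J$-tuple $\Phi$ of matrices, and a change of basis replaces $\Phi$ by $C\Phi\varphi(C)^{-1}$, where $\varphi(C)_j=C_{j-1}(v^p)$. All matrices below are $J$-tuples.

Put $E=v+p$. Let $\mathcal I(A)$ and $\mathcal I_1(A)$ be the preimages of $B(A)$ and $U(A)$ in $G(A[[v]])$. We recall the following from \cite[\S\S5.1, 5.4, 7.1, 7.2]{MLM}. Part (c) is Kisin's connection \cite{Ki1}.

\begin{proposition}\label{input}
Let $\mu=b+d$ with $d$ small, let $\tau=\tau(s,\mu)$, and assume $R^\tau\neq0$. Then $R^\square$ is topologically generated by the matrix entries of the elements of $G_{K_\infty}$. Moreover, the \'etale $\varphi$-module over $R^\tau$ has a basis in which $\Phi=Xv^\mu$, where $X$ has entries in $R^\tau[[v]]$ and:
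\begin{enumerate}
\item[(a)] $X(0)s$ is upper triangular;
\item[(b)] the $k\times k$ minors of $X$ are divisible by $E^{k(k-1)/2}$, and $\det X$ is a unit multiple of $E^{n(n-1)/2}$;
\item[(c)] at each $\overline{\mathbb Q}_p$-point of $R^\tau$, the equation
\begin{equation}\label{conn}
\mathcal N=v\frac{d\Phi}{dv}\Phi^{-1}+p\,\Phi\varphi(\mathcal N)\Phi^{-1}
\end{equation}
has a solution which is meromorphic on the open unit disc and has at most a simple pole at $v=-p$.
\end{enumerate}
These properties are preserved by changes of basis in $\mathcal I$.
\end{proposition}

The matrix $Xs$ is the matrix $A$ of the Breuil--Kisin module in \cite{MLM}. The $\mathcal I(\F)$-double coset of its reduction is called the \emph{shape}. Note that for $C\in\mathcal I(A)$, the matrix $\Ad(v^b)\varphi(C)$ lies in $G(A[[v]])$ and is diagonal mod $v^m$.

\begin{lemma}\label{rigid}
Let $A$ be $\F$ or $\F[\epsilon]$. Suppose that $X,X'\in G(A((v)))$ and their inverses have poles of order at most $2n$. If $X'v^b=CXv^b\varphi(C)^{-1}$, then $C\in\mathcal I(A)$.
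\end{lemma}

\begin{proof}
We have $\Ad(v^b)\varphi(C)=X'^{-1}CX$. If $C$ has a pole of order $k\geq1$, the left side has a pole of order at least $pk-(p-m)>k+4n$, which is impossible. So $C$ is integral. A nonzero entry of $C(0)$ below the diagonal would give a pole of order at least $m>4n$. The same applies to $C^{-1}$.
\end{proof}

\begin{definition}\label{nondeg}
The pair $(\rb,\tau)$ is \emph{nondegenerate} if $R^\tau\neq0$ and $\tau=\tau(s,b)$ for some $s$ and some generic $b$, such that each component of the reduction $\overline X$ has elementary divisors $v^{n-1},\dots,v,1$.
\end{definition}

\begin{remark}\label{scope}
The condition says that the shape lies in $Wv^\eta W$. A change of presentation $(s,b)$ conjugates the shape by the normalizer of $\mathcal I$, independently at each $j$, and costs at most $1$ in genericity. With this margin the condition is empty for $n=2$, and for $n=3$ it only excludes shapes having a component $v^{(1,1,1)}$.

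If $\rb$ is Fontaine--Laffaille with Hodge--Tate weights $\lambda+\eta$, its Frobenius matrix can be taken in $G(\F)v^{\lambda+\eta}$. By Lemma \ref{rigid}, the condition then holds for every generic $\tau(s,\lambda+\eta-x\eta)$, with $s,x\in W$, for which $R^\tau\neq0$.
\end{remark}

From now on we fix a nondegenerate pair and its weight $b$.

Let $A$ be a complete local $\OO$-algebra with residue field $\F$, and let $X$ be a lift of $\overline X$ to $A[[v]]$ satisfying (b). In each component some entry is a unit, and row operations clear the rest of its column. The complementary block is then $E$ times a matrix of size $n-1$ of the same kind. By induction, there is $u\in W$, depending only on $\overline X$, with the following property. Put
\[
\nu=u\eta,\qquad U'=uU^-u^{-1},\qquad \mathfrak n'=\Lie U'.
\]
Then every such $X$ factors as
\begin{equation}\label{factor}
X=\kappa\,h\,E^\nu,\qquad \kappa\in G(A[[v]]),\quad h=1+\sum\nolimits_{k=1}^{n-1}h_kE^{-k},\quad h_k\in\mathfrak n'(A),
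\end{equation}
where the $(i,l)$-entry of $h_k$ vanishes for $k>\nu_l-\nu_i$. The factorization is unique, since $A[[v]]=A[[E]]$. This $u$ is the element to be used in Section \ref{rep}.

\begin{lemma}\label{elim}
Let $d\in\XX$ have coordinates in $[-n,n]$. If $R^{\tau(s,b+d)}\neq0$ for some $s$, then $u^{-1}d$ is a sum of positive roots.
\end{lemma}

\begin{proof}
Let $\overline X'v^{b+d}$ be the residual matrix for this type. By Lemma \ref{rigid}, $\overline X'v^d=C\overline XD$, where $C$ and $D$ lie in $G(\F[[v]])$ and $D$ is diagonal mod $v^m$. Hence $\overline hv^{\nu-d}$ has the same elementary divisors as $\overline X'$, and it satisfies (b). Its principal minor on a set $I$ of indices has valuation $\sum_{i\in I}(\nu_i-d_i)$. Take for $I$ the positions of the $k$ smallest coordinates of $\nu$. We get $\sum_{i\in I}d_i\leq0$, with equality for $k=n$. This is the assertion.
\end{proof}

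Define $s_0\in W$ by $\overline\kappa(0)^{-1}\in U's_0B$, and put
\[
\tau_0=\tau(s_0,b),\qquad \ell_0=\ell(u^{-1}s_0).
\]
In \eqref{factor} we can write $\kappa=\kappa_1g$ uniquely, with $\kappa_1\in\mathcal I_1(A)$ and $g\in B^-(A)s_0^{-1}$. We call $X$, or the corresponding basis, \emph{normal} if $\kappa_1=1$.

Mod $p$, the operator $\Ad(\overline\Phi)\circ\varphi$ sends $\Lie\mathcal I_1$ into $v\Mat(\F[[v]])$, and it strictly raises positive $v$-adic valuations. So the equation $C=\overline\kappa_1^{\,-1}\Ad(\overline\Phi)\varphi(C)$ has a solution in $\mathcal I_1(\F)$. We use it to make $\overline X$ normal.

Any lift $X$ as above is then made normal by a unique $C\in\mathcal I_1(A)$ lifting $1$. Indeed, along a small extension, $C=1+\gamma$ multiplies $X$ on the left by $1+\gamma-\Ad(\overline\Phi)\varphi(\gamma)$, and $1-\Ad(\overline\Phi)\circ\varphi$ is bijective on $\Lie\mathcal I_1(\F)$.

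Put $R_s=R^{\tau(s,b)}$, and let
\[
R=\text{the image of }R^\square\text{ in }\prod\nolimits_{s\in W}R_s .
\]
A tilde will denote completed tensor product with the coordinate ring of the formal torus $\widehat T$. This adds $fn$ variables.

\begin{lemma}\label{coordinates}
There is a normal matrix $X=ghE^\nu$ over $\widetilde R$ which, over each $\widetilde R_s$, has properties (a), (b), (c) for $(s,b)$. The ring $\widetilde R$ is topologically generated by the coefficients of $g$ and $h$ and $d_0$ further elements.
\end{lemma}

\begin{proof}
Let $\mathcal D$ classify normal lifts $X$ together with a basis, lifting the given one, of the $G_{K_\infty}$-representation attached to $Xv^b$. Its ring is a power series ring in the coefficients of $g$ and $h$ and $d_0$ framing variables. The torus $\widehat T$ acts on $\mathcal D$ by change of basis of the $\varphi$-module. The action is free because of the framing, so $\mathcal D=\widehat T\times\mathcal D_0$ for a formally smooth slice $\mathcal D_0$.

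By Lemma \ref{rigid} and the uniqueness just proved, two points of $\mathcal D(\F[\epsilon])$ with the same framed representation differ by $\widehat T$. Hence the ring of $\mathcal D_0$ is topologically generated by the matrix entries of $G_{K_\infty}$.

Suppose $R_s\neq0$. By Lemma \ref{rigid} we can change the basis of Proposition \ref{input} by $\mathcal I(R_s)$ so that it lifts our residual basis. We then make it normal and move it into $\mathcal D_0$. This maps the ring of $\mathcal D_0$ to $\prod_sR_s$. The image is topologically generated by the matrix entries of $G_{K_\infty}$, so it is $R$ by Proposition \ref{input}. Now take the product with $\widehat T$.
\end{proof}

\subsection{A congruence from the connection}

We identify vectors with diagonal matrices. For $s\in W$ define $a(s),t(s)\in\XX\otimes\mathbb Z_p$ by
\[
a=b+\pi t,\qquad t=p\,s^{-1}a .
\]
We regard $a$ and $t$ as having coordinates in $\prod_s\widetilde R_s$. Put $Y=hE^\nu$ and
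\begin{equation}\label{Omega}
\Omega=v\frac{dY}{dv}Y^{-1}+YaY^{-1}=a+\nu+\frac{\xi-p\nu}{E}+\sum\nolimits_{k=2}^{n-1}\frac{\Omega_k}{E^k}.
\end{equation}
The coefficients $\xi$ and $\Omega_k$ lie in $\mathfrak n'$ and are polynomials in $h$ and $t$. Write $\mathfrak n=\Lie U$.

\begin{lemma}\label{monodromy}
In each $\widetilde R_s$, the following hold modulo $p^{m-3n}$:
\begin{equation}\label{equations}
\Omega_k=0\quad(k\geq2),\qquad \Ad(g)(pa+\xi)\in t+\mathfrak n .
\end{equation}
\end{lemma}

\begin{proof}
For $i=1,2$ put $A_i=\widetilde R_s\langle v/p^i\rangle$. In $A_2$, the element $E$ is $p$ times a unit. Let $\mathcal L$ be the set of $D\in p^{-n}\Mat(A_2)$ with $D(0)$ strictly upper triangular. For $D\in\mathcal L$, genericity gives
\[
\Delta(D):=p\Ad(v^b)\varphi(D)\in p^{-n-1}v^m\Mat(A_1)\subset p^{m-n-1}\Mat(A_1).
\]
By (a), the matrix $X(0)aX(0)^{-1}$ is upper triangular with diagonal $s^{-1}a$. By (b), $E^{n-1}X^{-1}$ is integral. Hence
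\[
D\longmapsto v\frac{dX}{dv}X^{-1}+X\bigl(a+\Delta(D)\bigr)X^{-1}-s^{-1}a
\]
is a contraction of $\mathcal L$. If $D$ is its fixed point, then $s^{-1}a+D$ solves \eqref{conn}.

At a $\overline{\mathbb Q}_p$-point, \eqref{conn} has only one solution in Laurent series. To see this, note that the difference $\delta$ of two solutions satisfies $\delta=p\Ad(Xv^b)\varphi(\delta)$, with $X(0)$ invertible. If $\delta\neq0$, a comparison of $v$-adic orders shows that $\delta$ has order $0$ and that $\delta(0)$ is upper triangular. Then $\delta_j(0)$ is conjugate to $p$ times the diagonal part of $\delta_{j-1}(0)$. This forces the diagonal parts to vanish, and then $\delta(0)=0$, a contradiction.

So by (c), the matrix $\Omega+Y\Delta(D)Y^{-1}$ has at most a simple pole at $E=0$. This holds at every $\overline{\mathbb Q}_p$-point, and hence over the reduced ring $\widetilde R_s[1/p]$. The coefficient of $E^i$ in $\Delta(D)$ is divisible by $p^{m-n-1-i}$. It follows that $p^{m-2n}$ divides $\Omega_k$ for $k\geq2$.

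Setting $v=0$ in \eqref{Omega} now gives $p\Omega(0)\equiv pa+\xi$ modulo $p^{m-3n}$. Since $\Ad(g)\Omega(0)=X(0)aX(0)^{-1}$, the second relation follows.
\end{proof}

\begin{lemma}\label{tinR}
The coordinates of $t$ lie in $\widetilde R$, and \eqref{equations} holds in $\widetilde R$ modulo $p^{N+1}$.
\end{lemma}

\begin{proof}
Put $R'=\widetilde R[t]\subset\prod_s\widetilde R_s$. It is local and finite over $\widetilde R$. The points $t(s)/p$ reduce mod $p$ to the regular $W$-orbit of $b$. Every function on this orbit is given by a polynomial of degree at most $N$: the product of the factors $x_{j,i}-b_{j,s_j(l)}$, over $j\in J$ and $i<l$, is supported at the single point $s^{-1}b$. By Nakayama's lemma the same interpolation property holds over $\mathbb Z_p$ for the points $t(s)/p$. Hence $p^N\prod_s\widetilde R_s\subset R'$. As $m-3n>2N$, the relations \eqref{equations} hold in $R'$ modulo $p^{N+1}$.

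If $R'\neq\widetilde R$, there is a surjection $R'\to\F[\epsilon]$ which kills the maximal ideal of $\widetilde R$. It sends $g$, $\xi$, $t$ to $\overline g$, $\overline\xi+\epsilon\dot\xi$, $\epsilon\dot t$, with $\dot t\neq0$. By \eqref{equations}, $\Ad(\overline g)\dot\xi\in\dot t+\mathfrak n$. But $\dot\xi\in\mathfrak n'$ is nilpotent, so $\dot t=0$, a contradiction.
\end{proof}

\subsection{Equations for the deformation ring}

Multiply \eqref{Omega} on the right by $h$ and compare coefficients. With $h_0=1$, we obtain mod $p$
\begin{equation}\label{recursion}
\bigl(k+\ad(a+\nu)\bigr)h_k=-\xi h_{k-1}\qquad(1\leq k<n).
\end{equation}
The operator on the left is invertible on $\mathfrak n'$, by genericity. So $\widetilde R$ is topologically generated by $g$, $\xi$, $t$ and the framing variables.

We now change coordinates. Put
\[
U_1=U'\cap s_0U^-s_0^{-1},\qquad U_2=uUu^{-1}\cap s_0U^-s_0^{-1}.
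\]
These groups have dimensions $N-\ell_0$ and $\ell_0$. Write $g^{-1}=n_1n_2s_0t_0$ with $n_i\in U_i$ and $t_0\in T$. By the choice of $s_0$ we have $\overline n_2=1$. Write also
\[
\Ad(n_1^{-1})(pa+\xi)=pa+\xi_1+\xi_2,\qquad \xi_1\in\Lie U_1,\quad \xi_2\in\mathfrak n'\cap\Ad(s_0)\mathfrak n .
\]
Let $\mathcal P$ be the power series ring over $\OO$ on the following variables, centered at lifts of their residues:
\begin{itemize}
\item the $N+fn$ \emph{dependent} variables $\xi_1,n_2,t$;
\item the $N+fn+d_0$ \emph{free} variables $n_1,\xi_2,t_0$ and the framing variables.
\end{itemize}
It surjects onto $\widetilde R$. Let $F_1,\dots,F_{N+fn}\in\mathcal P$ be the coordinates of
\begin{equation}\label{Fi}
\Ad(n_2^{-1})(pa+\xi_1+\xi_2)-s_0t\quad\text{modulo }\Ad(s_0)\mathfrak n,
\end{equation}
where $a=b+\pi t$. By Lemma \ref{tinR} there are $F_i'\equiv F_i$ mod $p^{N+1}$ which vanish in $\widetilde R$. We obtain a surjection
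\[
\mathcal R:=\mathcal P/(F'_1,\dots,F'_{N+fn})\longrightarrow\widetilde R .
\]

\begin{proposition}\label{jacobian}
\begin{enumerate}
\item If $\ell(u^{-1}s)>\ell_0$, then $R_s=0$.
\item If $R_{s_0}\neq0$, then $\widetilde R_{s_0}$ is the power series ring on the free variables.
\item In that case, fix a point $\widetilde R_{s_0}\to\OO$, and let $\mathfrak p_0\subset\widetilde R_{s_0}$ and $\mathfrak p\subset\mathcal R$ be its kernels. Then the kernel of $\mathfrak p/\mathfrak p^2\to\mathfrak p_0/\mathfrak p_0^2$ has the same length as $\OO/p^{\ell_0}$.
\item We have $\overline Xs_0\in\mathcal I(\F)\,v^{s_0^{-1}\nu}\,\mathcal I(\F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (a), over $\widetilde R_s[1/p]$ the flag $g^{-1}B=Y(0)sB$ lies in the Schubert cell $U'sB/B$, which has dimension $N-\ell(u^{-1}s)$. If $R_s\neq0$, the closure of this cell contains $\overline g^{-1}B$, and hence the cell of $s_0$. This proves (1).

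For $s=s_0$ the same observation gives $n_2=1$. Then $\xi_1\equiv0$ mod $p^{N+1}$ by \eqref{Fi}, and $t$ is constant. So the free variables generate $\widetilde R_{s_0}$. Their number equals its relative dimension, which proves (2).

By (2), the kernel in (3) is isomorphic to the quotient of $\mathfrak p/\mathfrak p^2$ by the free variables. This is the cokernel of the Jacobian matrix of the $F_i'$ with respect to the dependent variables. Modulo $p^{N+1}$ that matrix is the map
\[
(d\xi_1,dn_2,dt)\longmapsto d\xi_1+[\,pa+\xi_2,\,dn_2\,]+(p\pi-s_0)\,dt,
\]
projected to $\Lie U_1\oplus\Lie U_2\oplus\Lie T$. It is block triangular, and the blocks for $\xi_1$ and $t$ are invertible. The remaining block is the action of $pa+\xi_2$ on
\[
\Lie G\big/\bigl(\Lie TU'+\Ad(s_0)\Lie B\bigr)\simeq\Lie U_2 .
\]
This action is triangular, with diagonal entries $p\,\alpha(a)$ for the $\ell_0$ roots $\alpha$ of $U_2$. Each $\alpha(a)$ is a unit and $\ell_0\leq N$. So the determinant is $p^{\ell_0}$ times a unit, which proves (3).

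For (4), write
\[
\overline Xs_0=\overline t_0^{\,-1}v^{s_0^{-1}\nu}\cdot s_0^{-1}\gamma s_0,\qquad \gamma=v^{-\nu}\,\overline n_1^{\,-1}\overline h\,v^\nu\in U'(\F[v]).
\]
The factor $\overline n_1$ does not contribute to $\gamma(0)$. So the entry of $\gamma(0)$ at a root $\alpha$ of $U'$ of height $k$ is the $\alpha$-entry of $\overline h_k$. By \eqref{recursion}, this is a multiple of the product of the entries of $\overline\xi$ at the $k$ simple roots of $U'$ with sum $\alpha$. These entries agree with those of $\Ad(\overline n_1^{\,-1})\overline\xi=\overline\xi_2$, which lies in $\Ad(s_0)\mathfrak n$. Hence $\gamma(0)\in s_0Us_0^{-1}$, as required.
\end{proof}

\section{Integral models}\label{int}

Let $R_\infty$ be a power series ring over $R^\square$. For a quotient $A$ of $R^\square$, put $A^\infty=A\otimes_{R^\square}R_\infty$.

\begin{definition}
A \emph{patching functor of multiplicity} $r_0\geq1$ is an exact $\OO$-linear functor $M$, from finitely generated $\Lambda$-modules to finitely generated $R_\infty$-modules, with the following property. Let $\tau=\tau(s,b+d)$ with $d$ small, and let $V\subset\sigma(\tau)$ be a lattice. Then $M(V)$ is zero or a maximal Cohen--Macaulay $(R^\tau)^\infty$-module, and $M(V)[1/p]$ is locally free of rank $0$ or $r_0$ at each point.
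\end{definition}

In this section we fix such a functor, and we assume:
\begin{equation}\label{ext}
M\text{ does not vanish on lattices in }\sigma(\tau_0).
\end{equation}
In particular $R_{s_0}\neq0$. We verify \eqref{ext} in the global setting in Section \ref{auto}. Put $z_0=\pi(u^{-1}s_0)$, so that $\sigma(\tau_0)=\Theta^{z_0}$ and $\ell(z_0)=\ell_0$.

\subsection{Connecting the two computations}

\begin{lemma}\label{kills}
The functor $M$ kills every simple subquotient of $P$ other than the $\sigma_w$. It kills every simple subquotient of $P^{z_0}$ other than $\sigma_{z_0}$.
\end{lemma}

\begin{proof}
Let $c$ be a weight of $L(\omega_w)$ with $M(\sigma(w,c))\neq0$, and put $d=c-u\omega_w$. By Proposition \ref{K0}(1), $\sigma(w,c)$ occurs in some $\Theta_s(b+d)$. So $R^{\tau(s,b+d)}\neq0$, and Lemma \ref{elim} gives $u^{-1}c\geq\omega_w$. Hence $c=u\omega_w$.

If $\sigma_w$ occurs in $\Theta^{z_0}$ and $w\neq z_0$, then $\ell(w)>\ell_0$ by \eqref{triang}. But $\sigma_w$ also occurs in $\Theta^w$, whose deformation ring is zero by Proposition \ref{jacobian}(1).
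\end{proof}

We use the following form of \cite[Theorem 2.4]{Di}. Let $A$ be a complete local Noetherian $\OO$-algebra, and let $\mathfrak p$ be an ideal with $A/\mathfrak p=\OO$. Let $H$ be an $A$-module which is finite and free over $\OO$ and has $\mathfrak p$ in its support. Let $A_H$ be the image of $A$ in $\End(H)$, let $I\subset A_H$ be the annihilator of $\mathfrak p$, and let $r_0$ be the rank of $H[\mathfrak p]$. Suppose that $\operatorname{rank}_\OO H\leq r_0\operatorname{rank}_\OO A_H$ and that
\[
r_0\cdot\operatorname{length}(\mathfrak p/\mathfrak p^2)\leq\operatorname{length}\bigl(H/(H[\mathfrak p]+H[I])\bigr)<\infty .
\]
Then $H$ is free of rank $r_0$ over $A$.

\begin{theorem}\label{free}
The module $M(P)$ is free of rank $r_0$ over $R^\infty$. The map $\mathcal R\to\widetilde R$ is an isomorphism, and $R$ is a complete intersection.
\end{theorem}

\begin{proof}
Extend scalars to get a functor $\widetilde M$ over $\widetilde R_\infty$. Let $\mathcal R^\infty$ be obtained from $\mathcal R$ by adjoining the variables of $R_\infty$ over $R^\square$. By Proposition \ref{jacobian}(2) we have surjections
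\[
\mathcal R^\infty\longrightarrow\widetilde R^\infty\longrightarrow\widetilde R^\infty_{s_0}=\OO[[y_1,\dots,y_D]].
\]
By prime avoidance we can lift the $y_i$ to $\mathcal R^\infty$ so that $\varpi,y_1,\dots,y_D$ is a system of parameters of $\widetilde R^\infty$. Put $A=\mathcal R^\infty/(y)$, and let $\mathfrak p$ be the kernel of the resulting map $A\to\OO$. By Proposition \ref{jacobian}(3), $\mathfrak p/\mathfrak p^2$ has the same length as $\OO/p^{\ell_0}$.

Let $V$ be a lattice in a sum of the $\Theta^z$. Then $\widetilde M(V)$ is zero or maximal Cohen--Macaulay over $\widetilde R^\infty$. So $H(V)=\widetilde M(V)/(y)$ is finite and free over $\OO$, and $H(-)$ is exact on short exact sequences of such lattices. Put $H=H(P)$. Then
\[
H[1/p]=\bigoplus\nolimits_zH(P^z)[1/p].
\]
The summands have disjoint supports, since a point in characteristic zero has only one inertial type. The rank condition on $M$ therefore shows that $H[1/p]$ is free of rank $r_0$ over $A_H[1/p]$.

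By \eqref{ext}, $H(P^{z_0})\simeq\OO^{r_0}$, with $A$ acting through $A/\mathfrak p$. It follows that
\[
H[\mathfrak p]=H(P[z_0]),\qquad H/H[I]=H(P^{z_0}).
\]
By Proposition \ref{congruence}, the lattices $P[z_0]$ and $p^{\ell_0}P^{z_0}$ have the same image under $e_{z_0}$. By Lemma \ref{kills}, $M$ takes the same value on each of them as on their sum. Hence
\[
H/(H[\mathfrak p]+H[I])\simeq(\OO/p^{\ell_0})^{r_0}.
\]
The criterion now shows that $H$ is free of rank $r_0$ over $A$.

Since $y$ is a regular sequence on $\widetilde M(P)$, this module is free of rank $r_0$ over $\mathcal R^\infty$. In particular it is faithful, so $\mathcal R=\widetilde R$. The number of equations of $\mathcal R$ equals its codimension in $\mathcal P$, so it is a complete intersection. Removing the variables of $\widehat T$ gives the theorem.
\end{proof}

Up to formally smooth factors, $R/\varpi$ is therefore a completed local ring of the Steinberg scheme of pairs consisting of an element $\xi\in\mathfrak n'$ and a flag stable under $\xi$.

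\subsection{Integral models}

Let $\Lambda_P$ be the image of $\Lambda$ in $\End_\OO(P)$. The inertial type is locally constant on $\operatorname{Spec}R[1/p]$. This defines a map $Z\subset\OO^W\to R[1/p]$, through which $Z$ acts on $M(P)$. By Theorem \ref{free} its image lies in $R^\infty\cap R[1/p]=R$. So for a finitely generated $\Lambda_P$-module $V$ we may define
\[
\mathcal M(V)=\Hom_Z(eP,R)\otimes_{e\Lambda e}eV .
\]
This definition makes no reference to $M$.

\begin{theorem}\label{formula}
On finitely generated $\Lambda_P$-modules there is a natural isomorphism
\[
M(V)\simeq\bigl(\mathcal M(V)\otimes_RR^\infty\bigr)^{\oplus r_0}.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{kills} and Nakayama's lemma, $M$ kills every finitely generated $\Lambda_P$-module which is killed by $e$.

The natural map $\Lambda_Pe\to\Hom_Z(eP,P)$ is injective, and by Proposition \ref{centralizer} its cokernel is killed by $e$. A finite presentation of $eP$ over $Z$ expresses $\Hom_Z(eP,P)$ as the kernel of a map between powers of $P$, given by a matrix over $Z$. Since $M$ is exact, we obtain
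\[
M(\Lambda_Pe)=\Hom_Z(eP,M(P))\simeq\bigl(\Hom_Z(eP,R)\otimes_RR^\infty\bigr)^{\oplus r_0}.
\]
The last step uses Theorem \ref{free} and the flatness of $R^\infty$ over $R$. These isomorphisms respect the right action of $e\Lambda e$.

For any $V$, the kernel and cokernel of $\Lambda_Pe\otimes_{e\Lambda e}eV\to V$ are killed by $e$. Hence $M(V)=M(\Lambda_Pe)\otimes_{e\Lambda e}eV$.
\end{proof}

\begin{corollary}\label{CM}
Let $z=\pi(u^{-1}s)$. Then $M(P^z)$ is free of rank $r_0$ over $R_s^\infty$. In particular every nonzero $R_s$ is Cohen--Macaulay, and $M(V)$ has full support in $\operatorname{Spec}R_s^\infty$ for every lattice $V\subset\Theta_s(b)$.
\end{corollary}

\begin{proof}
The module $M(P^z)$ is the image of $M(P)$ in the summand of $M(P)[1/p]$ of type $\tau(s,b)$. Now apply Theorem \ref{free}.
\end{proof}

Let $\tau=\tau(s,b)$, and let $\rho$ be an $\OO$-point of $R^\tau$. The fibre of $\mathcal M(V)[1/p]$ at $\rho$ is one and the same line for all lattices $V\subset\sigma(\tau)$. Let $\mathfrak l(V)$ be the image of $\mathcal M(V)$ in this line. Then
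\[
\mathfrak l(V+V')=\mathfrak l(V)+\mathfrak l(V'),\qquad \mathfrak l(\varpi V)=\varpi\,\mathfrak l(V).
\]
There are finitely many homothety classes of lattices in $\sigma(\tau)$, so the following makes sense.

\begin{definition}\label{model}
Fix a lattice $\mathfrak l_0$ in the line. Let $\sigma(\tau)_\rho$ be the largest lattice $V\subset\sigma(\tau)$ with $\mathfrak l(V)\subset\mathfrak l_0$. Its homothety class does not depend on $\mathfrak l_0$.
\end{definition}

\section{Automorphic forms}\label{auto}

Let $F/F^+$ be a CM extension which is unramified at all finite places, with $F^+\neq\mathbb Q$. Assume that $p$ is unramified in $F^+$ and that the places above $p$ split in $F$. Choose a place of $F$ above each of them, and put $K=F^+\otimes\mathbb Q_p$. Fix a definite unitary group of rank $n$ for $F/F^+$ which is quasi-split at all finite places.

Let $\overline r:G_F\to GL_n(\F)$ be automorphic for this group and unramified outside $p$, and let $\rb$ be its restriction to $G_K$. We assume:
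\begin{enumerate}
\item $\overline r(G_{F(\zeta_p)})$ is adequate, and $\zeta_p$ is not in the field cut out by $\ad\overline r$;
\item $\overline r$ is potentially diagonalizably automorphic.
\end{enumerate}
Condition (2) holds, for example, if $\overline r$ has an automorphic lift which is Fontaine--Laffaille at $p$.

Outside $p$ we take hyperspecial level, except for the usual Iwahori-type level at one auxiliary place where all lifts of $\overline r$ are unramified. Let $\widetilde H$ be the completed cohomology with coefficients in $\OO$, localized at the maximal ideal $\mathfrak m$ of $\overline r$. Duals and twists are normalized as in \cite{Lat}.

The Taylor--Wiles--Kisin method gives a patching functor $M$ of some multiplicity $r_0$, which comes from the auxiliary place. See \cite[\S4]{EG}, \cite[\S\S2, 4]{CEG} and \cite[Appendix A]{MLM}. An automorphic lift $r:G_F\to GL_n(\OO)$ of this tame level defines a point $x:R_\infty\to\OO$ above $\rho=r|_{G_K}$. Naturally in $V$, we have
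\begin{equation}\label{special}
\begin{aligned}
\Hom_{R_\infty}(M(V),\OO_x)&=\Hom_{GL_n(\OO_K)}(V,\widetilde H[r]),\\
\Hom_{R_\infty}(M(V),\F)&=\Hom_{GL_n(\OO_K)}\bigl(V,(\widetilde H/\varpi)[\mathfrak m]\bigr).
\end{aligned}
\end{equation}

We also need the modularity of extremal weights, due to Le, Le Hung, Levin and Morra \cite{Ext}. Suppose that $\rb|_{G_{K_\infty}}$ comes from a Breuil--Kisin module of generic type $\tau'$ and of shape $v^{w\eta}$, for some $w\in W$. Then, by the definition of extremal weights \cite[\S3]{Ext}, the reduction of $\sigma(\tau')$ contains an extremal weight of $\rb$. Under (1) and (2), every extremal weight of a generic $\rb$ is a modular weight of $\overline r$ \cite[\S1.1]{Ext}.

\begin{theorem}\label{global}
Let $r$ be an automorphic lift of $\overline r$ as above, and suppose that $\rho=r|_{G_K}$ is potentially crystalline with Hodge--Tate weights $\eta$ and type $\tau$. Assume that $(\rb,\tau)$ is nondegenerate. Then for every embedding $\iota:\sigma(\tau)\to\widetilde H[r][1/p]$, the lattice $\iota^{-1}(\widetilde H[r])$ is homothetic to $\sigma(\tau)_\rho$. In particular its homothety class depends only on $\rho$.
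\end{theorem}

\begin{proof}
By Proposition \ref{jacobian}(4), the matrix $\overline Xs_0$ defines a Breuil--Kisin module for $\rb$ of type $\tau_0$ and shape $v^{s_0^{-1}u\eta}$. So the reduction of $\sigma(\tau_0)$ contains a modular weight. Hence \eqref{ext} holds, and Theorem \ref{formula} applies.

By that theorem and \eqref{special}, $\iota$ corresponds to a nonzero $r_0$-tuple of linear forms on the line of Definition \ref{model}. For a lattice $V$, we have $\iota(V)\subset\widetilde H[r]$ exactly when all these forms are integral on $\mathfrak l(V)$. This condition reads $\mathfrak l(V)\subset\mathfrak l_0$, for a lattice $\mathfrak l_0$ which depends only on $\iota$. The largest such $V$ is $\sigma(\tau)_\rho$.
\end{proof}

The verification of \eqref{ext} used only $\overline r$. So Theorem \ref{formula}, Corollary \ref{CM} and \eqref{special} also give the following.

\begin{corollary}
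Let $\overline r$ be as above, and let $(\rb,\tau)$ be nondegenerate.
\begin{enumerate}
\item Let $r$ be a polarized lift of $\overline r$, with the multiplier fixed in the patching construction. If $r$ is unramified outside $p$ and potentially crystalline of type $\tau$ with Hodge--Tate weights $\eta$, then $r$ is automorphic.
\item A constituent $\sigma$ of the reduction of $\sigma(\tau)$ occurs in the $GL_n(\OO_K)$-socle of $(\widetilde H/\varpi)[\mathfrak m]$ with multiplicity $r_0\cdot\dim_\F(\mathcal M(\sigma)\otimes_R\F)$.
\item If $V\subset\sigma(\tau)$ is the lattice with cosocle $\sigma_{w_0}$, then the space of $GL_n(\OO_K)$-maps $V\to(\widetilde H/\varpi)[\mathfrak m]$ has dimension $r_0$.
\end{enumerate}
\end{corollary}

For $n=3$ and semisimple $\rb$, part (3) is a case of the multiplicity one theorem of \cite{Lat}.

\begin{thebibliography}{99}

\bibitem{AJS} H.~H. Andersen, J.~C. Jantzen, W. Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).

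\bibitem{Br} C. Breuil, \emph{Sur un probl\`eme de compatibilit\'e local-global modulo $p$ pour $GL_2$}, J. Reine Angew. Math. 692 (2014).

\bibitem{BHS} C. Breuil, E. Hellmann, B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).

\bibitem{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $GL_2$}, Invent. Math. 234 (2023).

\bibitem{BP} C. Breuil, V. Pa\v sk\=unas, \emph{Towards a modulo $p$ Langlands correspondence for $GL_2$}, Mem. Amer. Math. Soc. 216 (2012).

\bibitem{CEG} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v sk\=unas, S.~W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).

\bibitem{Chan} H. Chan, \emph{Breuil's lattice conjecture for $GL_2(K)$}, arXiv:2512.00178.

\bibitem{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

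\bibitem{Di} F. Diamond, \emph{The Taylor--Wiles construction and multiplicity one}, Invent. Math. 128 (1997).

\bibitem{EG} M. Emerton, T. Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu 13 (2014).

\bibitem{EGS} M. Emerton, T. Gee, D. Savitt, \emph{Lattices in the cohomology of Shimura curves}, Invent. Math. 200 (2015).

\bibitem{FLH} T. Feng, B.~V. Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, arXiv:2310.07006.

\bibitem{HJ} B. Haastert, J.~C. Jantzen, \emph{Filtrations of the discrete series of $SL_2(q)$ via crystalline cohomology}, J. Algebra 132 (1990).

\bibitem{HHS} E. Hellmann, V. Hernandez, B. Schraen, \emph{Patching and multiplicities of $p$-adic eigenforms}, preprint (2024).

\bibitem{Hum} J.~E. Humphreys, \emph{Modular representations of finite groups of Lie type}, London Math. Soc. Lecture Note Ser. 326 (2006).

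\bibitem{IKM} S.~B. Iyengar, C.~B. Khare, J. Manning, \emph{Congruence modules and the Wiles--Lenstra--Diamond numerical criterion in higher codimensions}, arXiv:2206.08212.

\bibitem{Ja81} J.~C. Jantzen, \emph{Zur Reduktion modulo $p$ der Charaktere von Deligne und Lusztig}, J. Algebra 70 (1981).

\bibitem{Ja} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc. (2003).

\bibitem{Ki1} M. Kisin, \emph{Crystalline representations and $F$-crystals}, Progr. Math. 253 (2006).

\bibitem{Ki2} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem{Le1} D. Le, \emph{Lattices in the cohomology of $U(3)$ arithmetic manifolds}, Math. Ann. 372 (2018).

\bibitem{Le2} D. Le, \emph{Multiplicity one for wildly ramified representations}, Algebra Number Theory 13 (2019).

\bibitem{Lat} D. Le, B.~V. Le Hung, B. Levin, S. Morra, \emph{Serre weights and Breuil's lattice conjecture in dimension three}, Forum Math. Pi 8 (2020).

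\bibitem{MLM} D. Le, B.~V. Le Hung, B. Levin, S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem{Ext} D. Le, B.~V. Le Hung, B. Levin, S. Morra, \emph{Extremal weights and a tameness criterion for mod $p$ Galois representations}, arXiv:2206.06442.

\bibitem{K1} D. Le, B.~V. Le Hung, S. Morra, \emph{$K_1$-invariants in the mod $p$ cohomology of $U(3)$ arithmetic manifolds}, arXiv:2403.09843.

\bibitem{Red} D.~A. Reduzzi, \emph{Reduction mod $p$ of cuspidal representations of $GL_2(\F_{p^n})$ and symmetric powers}, arXiv preprint (2009).

\bibitem{So} W. Soergel, \emph{On the relation between intersection cohomology and representation theory in positive characteristic}, J. Pure Appl. Algebra 152 (2000).

\end{thebibliography}

\end{document}
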